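\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\VV}{\mathbb V}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\JJ}{\mathsf J}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\mb}{\mathbf 1}

\title[Mean-field limit for point masses in $2+1$ gravity]{Mean-field limit for point masses in $(2+1)$-dimensional general relativity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the Einstein--Vlasov system in $2+1$ dimensions from the exact general relativistic dynamics of $N$ point masses. The particles are conical singularities with deficit angle of order $1/N$, and their initial positions and velocities are sampled independently. We use no cutoff, symmetry or smallness assumption, and the cosmological constant is arbitrary. Given a smooth solution with Cauchy surface $\R^2$ and compactly supported matter, we show that with high probability the particle spacetime exists without collisions on any prescribed compact region. Its metric and all of its worldlines converge uniformly, at the rate $N^{-1/2+o(1)}$. The proof compares the two spacetimes by averaging parallel transports over a sector of directions.
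\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the derivation of the Einstein--Vlasov system from particle dynamics. The unknowns are a Lorentzian metric $g$ and a density $f\ge0$ on the bundle of future unit timelike vectors, subject to
\begin{equation}\label{EV}
\left\{\begin{array}{l}
\displaystyle \mathrm{Ric}(g)-\tfrac12R(g)\,g+\Lambda g=\int p^\flat\otimes p^\flat\,f(x,p)\,dp,\\[3mm]
f \mbox{ is invariant under the geodesic flow of } g.
\end{array}\right.
\end{equation}
This is the standard model of collisionless matter in general relativity, see \cite{And}. It is meant to describe many small bodies falling freely in the field that they create. One would therefore like to obtain it as the limit of exact solutions of Einstein's equations with $N$ particles of mass of order $1/N$.

In $3+1$ dimensions point masses are not admissible sources \cite{GT}. In $2+1$ dimensions they are \cite{Sta,DJH,DJ}. With the units of \eqref{EV}, a particle of mass $m$ is a timelike line around which the total angle is $2\pi-m$, and spacetime has constant curvature $\Lambda$ away from these lines. For $\Lambda=0$ the same geometries describe parallel cosmic strings in $3+1$ dimensions. This $N$-body problem has been studied through flat connections and braids \cite{AT,Wit,Car,CCV}, polygonal slicings \cite{tH}, conformal coordinates \cite{BCV} and the geometry of cone manifolds \cite{BG,BS,BBS}. These works deal with a fixed number of particles.

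For Newtonian systems the limit $N\to\infty$ is classical when the force is smooth \cite{BH,Dob}. Singular forces are treated in \cite{HJ}, and the Coulomb force with a cutoff in \cite{LP}. Discontinuous interactions are treated in \cite{Hau} in one dimension, and in \cite{CCHS} for particles that interact within sharp regions such as vision cones. Recently the Vlasov--Poisson system was derived without cutoff in two dimensions \cite{DuJ}, and for short times in three dimensions \cite{HL1,HL2}. For \eqref{EV}, the closest result that we know is the convergence of a scheme with smoothed particles in spherical symmetry \cite{RR}.

We prove the mean-field limit for the $(2+1)$-dimensional problem. To our knowledge this is the first derivation of \eqref{EV} from point masses that solve Einstein's equations exactly. There are three difficulties. First, there is no background on which to compare the two dynamics, and the existence of the particle spacetime for a time independent of $N$ is part of the question. Second, the interaction is discontinuous and non-commutative. Passing on one side of a particle or on the other changes the motion by a rotation about its worldline, however close the passage is. Third, a pair of particles might wind around each other many times, and so accumulate many such rotations.

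We use the Chern--Simons description of \cite{AT,Wit}, in which the particles carry holonomies and evolve by braiding \cite{Car,CCV}. We compare the two spacetimes by averaging parallel transports along rays that point to the left. In the resulting coordinates each particle is influenced only by those in a sector on its left. The equations are thus triangular, which is why the total mass need not be small. The sharp boundary of the sector is handled as in \cite{CCHS}: a displacement of size $\rho$ changes its indicator function only in a strip of width $\rho$, whose mass is controlled by the bounded limiting density. We also use the weight $\sqrt{\log N}$ between position and velocity errors from \cite{LP}. Winding is ruled out because geodesics develop to straight lines. Collisions are ruled out by an algebraic condition on the initial holonomies.

Section 2 contains the assumptions, the description of the particle system and the main theorem. Section 3 gives the stability estimates. In Section 4 we construct the particle spacetime and complete the proof. Section 5 lists some examples.

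\section{Preliminaries \& Main Results}

\subsection{Model spaces: Notation}

Let $\R^{2,1}$ be Minkowski space, with product $\langle\cdot,\cdot\rangle$, and let $\HH$ be its hyperboloid of future unit timelike vectors. Set
\[
\VV=\R^{2,1}\oplus\R,\qquad o=(0,1),\qquad Q(v,\lambda)=\Lambda\langle v,v\rangle+\lambda^2 .
\]
The component $\X$ of $\{Q=1\}$ through $o$ is the Lorentzian space of constant curvature $\Lambda$, and $T_o\X=\R^{2,1}$. The identity component $G$ of its isometry group acts linearly on $\VV$. Its Lie algebra $\mathfrak g$ consists of the matrices
\[
\xi(\omega,b)=\begin{pmatrix}\omega&b\\-\Lambda b^\flat&0\end{pmatrix},\qquad \omega\in\mathfrak{so}(2,1),\quad b\in\R^{2,1}.
\]
We write $|\cdot|$ for Euclidean norms and the associated operator norms.

For $p\in\HH$, let $J(p)\in\mathfrak{so}(2,1)\subset\mathfrak g$ generate the clockwise rotations about $p$ with unit angular speed. These matrices lie in one adjoint orbit $\OO$, which is a connected analytic manifold of dimension four. We call its elements \emph{generators}. A generator $J$ rotates $\X$ about a timelike geodesic in $\X\cap\ker J$, and $\ker J(p)=\mathrm{span}(o,p)$. The map $J\mapsto\ker J$ is a local diffeomorphism from $\OO$ to the Grassmannian of planes in $\VV$.

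\subsection{Limiting kinetic equation: Assumptions}

Points of spacetime are written $x=(t,z)$, with $z=(s,y)\in\R^2$. Fix $T,L>0$ and put $\KK=(-L,L)^2$ and $\Omega=(-T,T)\times\KK$. We assume:
\begin{itemize}
\item {\bf (H1)}: $(g,f)$ is a smooth solution of \eqref{EV} on $[-T,T]\times\R^2$. The slices $\{t\}\times\R^2$ are spacelike, and $t$ increases to the future.
\item {\bf (H2)}: $f\not\equiv0$ has compact support, which lies over $[-T,T]\times\KK$.
\end{itemize}

Choose an oriented and time-oriented orthonormal coframe $e$, and use it to identify tangent spaces with $\R^{2,1}$. Let $V(x,p)\in\R^2$ be the coordinate velocity of $p\in\HH$, so that $e(1,V(x,p))$ is parallel to $p$. The measures
\[
d\nu_t=f(t,z,p)\,dt(p)\sqrt{|\det g|}\;dz\,dp\quad\mbox{on }\R^2\times\HH
\]
have bounded densities and are transported by the geodesic flow. We denote their common mass by $\mu$ and set
\[
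m=\mu/N .
\]

Let $\omega$ be the Levi-Civita connection form. The Cartan connection $\nabla=d+\xi(\omega,e)$ acts on $\VV$-valued functions. It satisfies $\nabla o=e$, and $J(p)$ is parallel along a geodesic with unit tangent $p$. In three dimensions the Einstein tensor determines the curvature linearly. The first equation in \eqref{EV} therefore says that the curvature of $\nabla$ is
\begin{equation}\label{curv}
F=\int J(p)\,f(x,p)\;\iota_p\mathrm{vol}_g\;dp .
\end{equation}
In particular $\nabla$ is flat on the half-space $H=\{s\le-L\}$. We fix a parallel trivialization there.

\subsection{Particle system: Cone spacetimes}

The \emph{model cone} is obtained from a neighbourhood of a timelike geodesic of $\X$ by removing a wedge of angle $m$ and gluing its two faces by the rotation.

\begin{definition}
A cone spacetime with $N$ particles is a three-manifold with $N$ disjoint curves, called worldlines, whose complement is locally isometric to $\X$, and which near each point of a worldline is isometric to the model cone near a point of its axis.
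\end{definition}

These are the exact solutions of Einstein's equations with $N$ point masses $m$ \cite{DJH,DJ}. The changes of chart define a flat bundle with fibre $\VV$. The charts themselves define a section of it, the \emph{developing section}. The Cauchy data on a surface are the restrictions of this bundle and of this section. We first describe the bundle.

\begin{definition}
A state at time $t$ consists of distinct points $z_k=(s_k,y_k)\in\KK$, $1\le k\le N$, a flat $G$-bundle $(E,D)$ with fibre $\VV$ over their complement in $\R^2$, a parallel trivialization of $E$ over $H$, and parallel generators $J_k$ near $z_k$, such that the clockwise holonomy around $z_k$ is $e^{mJ_k}$.
\end{definition}

Put $x_k=(t,z_k)$. We define the fibre of $E$ at $x_k$ by parallel transport from the left. Given the points and disjoint arcs that join them to $H$, a state is the same as an element of $\OO^N$. If the points move continuously without meeting, the bundle extends uniquely to a flat bundle over the complement of their worldlines. A motion of the points thus determines a state at each time.

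\subsection{Comparison frames: Averaging over a sector}

For $x\in\{t\}\times\KK$ and $|\theta|\le1$, consider the ray $r\mapsto(t,z-r(1,\theta))$, $r\ge0$. Parallel transport along it to $H$ gives isomorphisms $P_\theta(x):E_x\to\VV$ for $D$ and $\bar P_\theta(x):\VV\to\VV$ for $\nabla$. Fix a probability density $w\in C_c^\infty(-1,1)$ and define
\[
U_\theta=\bar P_\theta^{-1}P_\theta,\qquad U=\int U_\theta\,w(\theta)\,d\theta,\qquad \alpha(x)=\sup_{\theta,\theta'}\big|U_\theta(x)U_{\theta'}(x)^{-1}-1\big| .
\]
The frame $U_\theta$ jumps when the ray passes a particle. If several particles lie on one ray, we let it pass them one at a time, in any order, and we count all intermediate frames among the $U_\theta$. These objects depend only on the particles with $s_k<s$.

If $\alpha\le1/2$, then $U$ is invertible and $|U_\theta U^{-1}-1|\le2\alpha$. Where $U$ is invertible we set
\[
q=U^{-1}o,\qquad \JJ_k=U(x_k)J_kU(x_k)^{-1}.
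\]
Differentiating $Uq=o$ gives
\begin{equation}\label{Dq}
U\,Dq=e-(\nabla U)q ,
\end{equation}
where $\nabla U$ is the covariant derivative for the pair of connections $D$ and $\nabla$. The developing section will be $q/\sqrt{Q(q)}$. It has to send each particle to its own axis.

\begin{definition}
A state is adapted if, for every $k$, the map $U(x_k)$ is invertible and
\begin{equation}\label{adapted}
J_k\,q(x_k)=0 .
\end{equation}
\end{definition}

Condition \eqref{adapted} will be our equation of motion. To compute $\nabla U$, let $x'=(t,z')$, and let $\Pi_{x,x'}$ be the transport for $\nabla$ along the segment from $x'$ to $x$. The matrix
\[
B(x;z',p')=\Pi_{x,x'}J(p')\Pi_{x,x'}^{-1}
\]
is smooth in all variables, and $|Bo|\le C|z-z'|$. For $s'<s$ let $\vt=(y-y')/(s-s')$. If $x$ moves with velocity $\zeta=(\zeta^t,\zeta^z)$ and $z'$ moves with coordinate velocity $v$, then $\vt$ changes at the rate
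\[
d\vt(\zeta)=\nabla_z\vt\cdot(\zeta^z-\zeta^tv).
\]
Under an integral over $(z',p')$ we take $v=V(x',p')$. For a particle we take $v=\dot z_k$, and write $\vt_k$, $d\vt_k$ and $r_k=|z-z_k|$. Sums and integrals that involve $\vt$ are restricted to $s'<s$.

\begin{lemma}\label{lem:var}
Let $U_k^-$ be the frame at $x$ just before the ray passes $z_k$. Then
\begin{align}
d_\theta U_\theta&=\Big(\sum_k(e^{mB_k}-1)\,\delta_{\vt_k}-\int B\,\delta_{\vt}\,d\nu_t\Big)U_{\theta-},\label{dtheta}\\
\nabla U&=-\sum_kw(\vt_k)\,d\vt_k\,(e^{mB_k}-1)U_k^-+\int w(\vt)\,d\vt\,B\,U_{\vt}\,d\nu_t .\label{dU}
\end{align}
Here, with $U_*(x_k)$ one of the frames of slope $\vt_k$ at $x_k$,
\begin{equation}\label{Bk}
B_k=U_k^-J_k(U_k^-)^{-1}=\Pi_{x,x_k}U_*(x_k)J_kU_*(x_k)^{-1}\Pi_{x,x_k}^{-1}.
\end{equation}
More precisely, near a configuration with $x\notin\{x_k\}$, the map $U$ is a continuous selection among finitely many smooth functions of $(x,z_1,\dots,z_N)$. There is one for each order of passage, and its derivative is \eqref{dU}. The same holds for $U(x_j)$ as a function of $(t,z_1,\dots,z_N)$.
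\end{lemma}

\begin{proof}
When $\theta$ increases through $\vt_k$, the ray moves from above $z_k$ to below it. So $P_\theta$ is multiplied on the right by $e^{mJ_k}$, with $J_k$ transported along the ray to $x$. Both transports along the ray factor through $x_k$, which gives \eqref{Bk}. Apart from these jumps, $P_\theta$ is constant in $\theta$ and parallel in $x$.

For the smooth connection, the variation of parallel transport in $(x,\theta)$ is
\[
\bar P^{-1}\nabla\bar P=\int_0^\infty\Pi\,(\iota_{\partial_r}F)\,\Pi^{-1}dr .
\]
At the point $z'=z-r(1,\theta)$ we have
\[
\iota_p\mathrm{vol}_g=dt(p)\sqrt{|\det g|}\;(ds'-V^sdt)\wedge(dy'-V^ydt).
\]
The contraction of this wedge product with $\partial_r$ is $r(d\theta-d\vt)$, and $dz'=r\,dr\,d\vt$. Hence \eqref{curv} gives
\[
\bar P^{-1}\nabla\bar P=\int\delta(\theta-\vt)\,(d\theta-d\vt)\,B\,d\nu_t .
\]
This proves \eqref{dtheta}. Once the order of the slopes is fixed, $U$ is a finite sum of integrals of smooth functions between consecutive slopes. Differentiating this sum gives \eqref{dU}.
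\end{proof}

In particular $U$ is locally Lipschitz. Along a Lipschitz path, \eqref{dU} holds almost everywhere for some order of passage. Our estimates will hold for every order.

\subsection{Particles to continuum: Mean-field limit}\label{sec:main}

Let $(\bar z_k(0),\bar p_k(0))$, $1\le k\le N$, be independent with law $\nu_0/\mu$. Let $(\bar z_k(t),\bar p_k(t))$ be the geodesics of $g$ with these data.

Initial data for Einstein's equations must satisfy constraints, which are built into the definition of a state. The \emph{initial state of the sample} has $z_k=\bar z_k(0)$, and its generators are defined in increasing order of $s_k$. Once those to the left of $z_k$ are known, so is $U(x_k)$. We let $J_k$ be the generator near $U_0(x_k)^{-1}J(\bar p_k(0))U_0(x_k)$ such that
\begin{equation}\label{init}
U(x_k)\ker J_k=\mathrm{span}(o,\bar p_k(0)).
\end{equation}
Thus the state is adapted, and particle $k$ has velocity $\bar p_k(0)$ in the frame $U$. This state and its section $q$ depend only on the sample and on the Cauchy data of $g$ at $t=0$.

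\begin{theorem}\label{main}
Assume {\bf (H1)}--{\bf (H2)}. There is a constant $C$ such that, for large $N$, the following holds with probability at least $1-CN^{-1/2}$.

The initial state of the sample is well defined. There is a structure of cone spacetime on $\Omega$, with bi-Lipschitz charts and $N$ particles of mass $\mu/N$, whose Cauchy data at $t=0$ are this state and the section $q/\sqrt{Q(q)}$. Its metric $g_N$ and its worldlines $t\mapsto(t,z_k(t))$ satisfy
\[
\|g_N-g\|_{L^\infty(\Omega)}+\max_{1\le k\le N}\|z_k-\bar z_k\|_{W^{1,\infty}(-T,T)}\le N^{-1/2}e^{C\sqrt{\log N}} .
\]
\end{theorem}

\begin{remark}
The particles do not collide, and any fixed number of them converge to independent geodesics of $g$. This is propagation of chaos. By the law of large numbers, their empirical measure and their stress-energy tensor converge weakly, in probability, to those of $f$. The times $\pm T$ and the mass $\mu$ are arbitrary.
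\end{remark}

\section{Mean-field limit: Stability estimates}

We treat $t\ge0$, since negative times are handled in the same way. For a constant $\kappa$ to be chosen, set
\[
\rho_0=N^{-1/2}\log^2N,\quad \rho(t)=\rho_0e^{\kappa t\sqrt{\log N}},\quad \e(t)=\rho(t)\sqrt{\log N},\quad \Delta=N^{-7/16}.
\]
Constants $C$, and those implicit in $O(\cdot)$, are independent of $N$ and $\kappa$. We take $N$ large in terms of $\kappa$.

\subsection{The sample}

Let $\bar\nu^N_t=m\sum_k\delta_{(\bar z_k(t),\bar p_k(t))}$. Fix a smooth function $\chi$ with values in $[0,1]$, equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. Define
\[
S_\theta(z)=\{z':s'<s,\ -1\le\vt\le\theta\},\qquad
\Gamma_r(z',p')=\chi\Big(\frac{|z-z'|}r\Big)w(\vt)\,d\vt(\zeta)\,B(x;z',p').
\]

\begin{lemma}\label{lem:sample}
With probability at least $1-CN^{-1/2}$, the following hold for all $x\in\overline\Omega$, $|\theta|\le1$, $|\zeta|\le1$ and $r\ge\rho_0$.
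\begin{itemize}
\item[(i)] Every disc of radius $r$ contains at most $CNr^2$ of the points $\bar z_k(t)$.
\item[(ii)] $\big|\int\mb_{S_\theta(z)}B\,d(\bar\nu^N_t-\nu_t)\big|\le C\rho_0$.
\item[(iii)] $\big|\int\Gamma_r\,d(\bar\nu^N_t-\nu_t)\big|\le C\rho_0$.
\item[(iv)] No three of the points $(\bar z_k(t),\dot{\bar z}_k(t))\in\R^4$ are within $3\Delta$ of each other.
\end{itemize}
\end{lemma}

\begin{proof}
First fix the parameters. Chernoff's and Hoeffding's inequalities show that (i) and (ii) fail with probability at most $Ce^{-cN\rho_0^2}$. The sum in (iii) has variance at most $C\log N/N$, and its terms are bounded by $C/(N\rho_0)$. By Bernstein's inequality, (iii) fails with probability at most $Ce^{-c\log^3N}$.

Take a union bound over a net of parameters of mesh $N^{-10}$. Then (i) extends to all parameters by enlarging the discs, and (iii) by the Lipschitz bounds on $\Gamma_r$. By (i), a strip of width $r\ge\rho_0$ has mass at most $Cr$. This extends (ii), because a small change of parameters alters the indicator only in two such strips.

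The geodesic flow is bi-Lipschitz on the support of $f$. A failure of (iv) thus gives three initial points within $C\Delta$ of each other. This has probability at most $CN^3\Delta^8=CN^{-1/2}$.
\end{proof}

From now on we work on this event. We call a state at time $t$ \emph{close} if it is adapted and
\begin{equation}\label{close}
|z_k-\bar z_k(t)|\le\rho(t),\qquad \beta_k:=|\JJ_k-J(\bar p_k(t))|\le\e(t)\qquad\mbox{for all }k.
\end{equation}
For a close state, (i) and a dyadic decomposition give
\begin{equation}\label{sums}
m\,\#\{k:r_k\le20\rho\}\le C\rho^2,\qquad \sum_k\frac m{r_k+\rho}\le C,\qquad \sum_k\frac m{(r_k+\rho)^2}\le C\log N .
\end{equation}

\subsection{Estimates at a fixed time}

\begin{lemma}\label{lem:alpha}
Suppose that $|z_k-\bar z_k|\le\rho$ for all $k$, and that $\alpha(x_k)\le1/2$ and $\beta_k\le1$ whenever $s_k<s$. Then
\begin{equation}\label{alpha}
\alpha(x)\le C\rho+Cm\sum_{s_k<s}\big(\alpha(x_k)+\beta_k\big).
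\end{equation}
In particular, $\alpha\le C\e$ on $\KK$ for a close state.
\end{lemma}

\begin{proof}
Let $\mathcal M(\theta)$ be the primitive, starting at $-1$, of the measure in brackets in \eqref{dtheta}. By \eqref{Bk},
\begin{equation}\label{Bk2}
B_k=B(x;z_k,\bar p_k)+O\big(\alpha(x_k)+\beta_k\big).
\end{equation}
So $\mathcal M$ has total variation at most $C$. Up to an error bounded by the right side of \eqref{alpha}, it equals
\[
m\sum_k\mb_{S_\theta(z)}(z_k)\,B(x;\bar z_k,\bar p_k)-\int\mb_{S_\theta(z)}B\,d\nu_t .
\]
This includes the intermediate frames, since a line carries mass at most $C\rho$. As in \cite[Lemma 2.2]{CCHS}, replacing $z_k$ by $\bar z_k$ changes the indicator only if $\bar z_k$ is within $\rho$ of $\partial S_\theta(z)$. These points have total mass at most $C\rho$. By Lemma \ref{lem:sample}(ii), $\sup|\mathcal M|$ is bounded by the right side of \eqref{alpha}.

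Now $Y_\theta=U_\theta U_{-1}^{-1}$ solves $dY=d\mathcal M\,Y_-$. By Gronwall's inequality, $Y$, $Y^{-1}$ and the total variation of $Y$ are bounded by $C$. Integration by parts gives
\[
Y_\theta-1=\mathcal M(\theta)Y_\theta-\int_{-1}^\theta\mathcal M\,dY ,
\]
and \eqref{alpha} follows. For a close state, apply \eqref{alpha} to the particles from left to right. Since $(1+Cm)^N\le e^{C\mu}$, we obtain $\alpha(x_k)\le C\e$ for all $k$, and then $\alpha\le C\e$ everywhere.
\end{proof}

\begin{lemma}\label{lem:dU}
Consider a close state and arbitrary velocities $\dot z_k$, and let $d_k=|\dot z_k-V(x_k,\bar p_k)|$. At every $x\in\{t\}\times\KK$, including the particles, the expression \eqref{dU} satisfies
\begin{equation}\label{est1}
|(\nabla_\zeta U)q|\le C\e|\zeta|+C|\zeta^t|\,m\sum_{s_k<s}d_k .
\end{equation}
If $\zeta^t=0$, or if $d_k\le C\e$ for all $k$, then also
\begin{equation}\label{est2}
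|(\nabla_\zeta U)U^{-1}|\le C|\zeta|\,\rho\log N+Cm\sum_{r_k\le3\rho}w(\vt_k)|d\vt_k(\zeta)| .
\end{equation}
\end{lemma}

\begin{proof}
Let $M$ be $1$ plus the supremum of $|U\,D_\zeta q|$ over unit spatial vectors $\zeta$ and points of $\KK$ other than the particles.

$\diamond$ $M$ is finite. The vector $q_k=q(x_k)$ lies in $\ker J_k$, so it extends to a parallel section on a punctured disc around $z_k$. The $k$-th term of \eqref{dU} vanishes on $q_k$, and the other terms are bounded near $z_k$. So $Uq_k$ is Lipschitz there and tends to $o$ at $z_k$. Hence $|U(q-q_k)|\le C'r_k$, with $C'$ depending on the state. Since $|d\vt_k|\le C/r_k$ in spatial directions, the $k$-th term of $(\nabla U)q$ is bounded near $z_k$. By \eqref{Dq}, $M<\infty$.

$\diamond$ Size of one jump. Integrate $Dq$ along the ray from $x_k$ to $x$. On this ray the parallel extension of $U_k^-$ equals $\Pi_{x,x'}U_*(x')$, and $U_*U^{-1}=1+O(\e)$. So $U_k^-q(x)$ lies within $CMr_k$ of the vector $U_k^-q_k\in\ker B_k$. Therefore
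\begin{equation}\label{jump}
|(e^{mB_k}-1)U_k^-q|\le CMmr_k .
\end{equation}

$\diamond$ Estimate of $(\nabla U)q$. By \eqref{jump}, replacing $\dot z_k$ by $V(x_k,\bar p_k)$ in \eqref{dU} costs at most $CM|\zeta^t|m\sum_{s_k<s}d_k$. After this replacement we may assume $|\zeta|=1$. Insert the cutoff $\chi(|z-z'|/\rho)$ in the sum and in the integral. By \eqref{jump} and \eqref{sums}, the discarded parts are $O(M\rho^2+\rho)$. In the remaining parts use
\[
(e^{mB_k}-1)U_k^-q=m\big(B(x;z_k,\bar p_k)o+O(\e)\big),\qquad U_\vt q=o+O(\e),
\]
which follow from \eqref{Bk2} and Lemma \ref{lem:alpha}. By \eqref{sums} the errors add up to $O(\e)$. We are left with
\[
\int\Gamma_\rho\,o\,d\nu_t-m\sum_k\Gamma_\rho(z_k,\bar p_k)\,o .
\]
Because $|Bo|\le C|z-z'|$, we have $|\nabla_{z'}\Gamma_\rho\,o|\le C/(|z-z'|+\rho)$. So replacing $z_k$ by $\bar z_k$ costs $O(\rho)$, and Lemma \ref{lem:sample}(iii) applies. Altogether
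\[
|(\nabla_\zeta U)q|\le C(\e+M\rho^2)|\zeta|+CM|\zeta^t|\,m\sum_{s_k<s}d_k .
\]
Taking $\zeta^t=0$ in \eqref{Dq} gives $M\le C+CM\rho^2$. Thus $M\le C$, and \eqref{est1} follows.

$\diamond$ Estimate of $(\nabla U)U^{-1}$. Insert the same cutoff. The discarded part of the sum gives the last term of \eqref{est2}, and that of the integral is $O(\rho|\zeta|)$. In the remaining parts, the replacements of $\dot z_k$, $e^{mB_k}-1$ and $U_\theta U^{-1}$ cost $O(\e|\zeta|)$ by \eqref{sums}. This time $|\nabla_{z'}\Gamma_\rho|\le C|\zeta|/(|z-z'|+\rho)^2$, so replacing $z_k$ by $\bar z_k$ costs $O(|\zeta|\rho\log N)$. Lemma \ref{lem:sample}(iii) concludes the proof.
\end{proof}

Let $\mathcal P$ and $\Pi$ be the transports for $D$ and $\nabla$ along a path of bounded length from $x$ to $x'$. If the integral of $|(\nabla U)U^{-1}|$ along the path is $O(\rho^2\log N)$, Gronwall's inequality gives
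\begin{equation}\label{transport}
U(x')\,\mathcal P\,U(x)^{-1}=\Pi+O(\rho^2\log N).
\end{equation}
This applies to every spatial segment of length at most $10\rho$. Indeed, $\vt_k$ is monotone along a segment, so $\int w(\vt_k)|d\vt_k|\le1$, and we use \eqref{est2} and \eqref{sums}. For the same reason it applies to an infinitesimal arc of at most one turn around a particle. So the segment may start or end at a particle, and may pass the particles that lie on it on either side.

\subsection{Estimates along the motion}

\begin{lemma}\label{lem:vel}
Along a Lipschitz motion through close states, $d_k\le C\e$ and $|\dot z_k-\dot{\bar z}_k|\le C\e$ for all $k$ and almost all $t$.
\end{lemma}

\begin{proof}
Differentiate \eqref{adapted} and use \eqref{Dq}. With $\dot x_j=(1,\dot z_j)$ we obtain
\[
\JJ_j\big(e(\dot x_j)-(\nabla_{\dot x_j}U)q\big)=0 .
\]
The matrix $J(\bar p_j)$ annihilates $e(1,V(x_j,\bar p_j))$. Also $|J(\bar p_j)e(0,v)|\ge c|v|$, because the slices are spacelike. Hence \eqref{close} and \eqref{est1} give
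\[
c\,d_j\le C\e(1+d_j)+Cm\sum_{s_k<s_j}d_k .
\]
Induction from left to right yields $d_j\le C\e$. Finally, $|V(x_j,\bar p_j)-\dot{\bar z}_j|\le C\rho$.
\end{proof}

It remains to follow the generators. We cannot simply integrate \eqref{est2} along a worldline, since we have no bound on the total variation of the slope between two nearby particles. We work on a shifted curve instead, and count the particles that pass between the two curves.

\begin{lemma}\label{lem:step}
Consider a Lipschitz motion through close states on $[t_0,t_1]$, with $t_1-t_0\le\rho:=\rho(t_0)$. Let $\bar\Pi$ be the transport for $\nabla$ along the $j$-th geodesic from $t_0$ to $t_1$. Then
\[
\JJ_j(t_1)=\bar\Pi\,\JJ_j(t_0)\,\bar\Pi^{-1}+O(\rho^2\log N).
\]
\end{lemma}

\begin{proof}
On this interval $\rho(t)\le2\rho$. Let $\mathcal I$ be the set of particles that come within $10\rho$ of $z_j$, including $j$. Its cardinality $n$ satisfies $mn\le C\rho^2$. By Lemma \ref{lem:vel},
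\[
\dot z_l(t)=v_l+O(\e),\qquad\mbox{where } v_l=\dot{\bar z}_l(t_0).
\]
By Lemma \ref{lem:sample}(iv), at most one $j'\in\mathcal I\setminus\{j\}$ has $|v_{j'}-v_j|\le\Delta$. We call it the slow partner, and we call the remaining members of $\mathcal I\setminus\{j\}$ fast. Again by (iv), a fast particle $l$ has $|v_l-v_j|>\Delta$ and $|v_l-v_{j'}|>\Delta$. If there is no slow partner, all references to $j'$ below are to be omitted.

\medskip\noindent{\bf Step 1. Choice of a shifted curve.}
There is $a\in\R^2$ with $\rho\le|a|\le2\rho$ such that $c(t)=z_j(t)+a$ has the following properties.
\begin{itemize}
\item[(a)] $m\sum_{l\in\mathcal I}\int_{t_0}^{t_1}|c-z_l|^{-1}dt\le C\rho^2$.
\item[(b)] For every fast $l$, the functions $(z_l-z_j)\cdot a^\perp$ and $(z_l-z_{j'})\cdot a^\perp$ are strictly monotone.
\item[(c)] Either $z_{j'}$ never lies on the segment $[z_j,c]$, or $|z_{j'}-z_j|<\rho$ throughout.
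\end{itemize}
To see this, choose $a$ uniformly in the annulus. The mean of $|a-b|^{-1}$ is at most $C/\rho$ for every $b$, so (a) holds with probability at least $1/2$. Property (b) fails with probability at most $Cn\e/\Delta=N^{-1/16+o(1)}$. The vector $z_{j'}-z_j$ changes by at most $2\Delta\rho$. If its initial length is below $\rho/2$, the second alternative in (c) holds. Otherwise its direction varies by $O(\Delta)$, and the first alternative fails with probability $O(\Delta)$.

By (a), the Lipschitz curve $c$ meets no particle. By (a) and \eqref{est2}, estimate \eqref{transport} holds along $c$. Let $\tau$ be the parallel trivialization of $E$ along $c$ which equals $U$ at time $t_0$. Let $W(t)$ be the generator $J_j$, transported along $[z_j(t),c(t)]$ and read in $\tau$. Particles on the segment may be passed on either side. We claim that
\begin{equation}\label{claim}
|W(t_1)-W(t_0)|\le Cmn\le C\rho^2 .
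\end{equation}

\medskip\noindent{\bf Step 2. Fast particles.}
By flatness, $W$ is constant while no other particle lies on the segment. Changing the side on which the segment passes a particle $l$ conjugates $W$ by $e^{\pm mJ_l}$, read in $\tau$. By \eqref{transport} this generator is bounded. Hence, in a small neighbourhood of any given time, $W$ oscillates by at most $Cm$ times the number of particles on the segment at that time.

Call a time \emph{special} if it is $t_0$, $t_1$, or a zero of one of the functions in (b). There are at most $2n+2$ special times. Each fast particle lies on the segment at most once, and it does so at a special time. So small neighbourhoods of the special times contribute $O(mn)$ to \eqref{claim}. It remains to show that $W$ changes by $O(m)$ between the endpoints of any compact interval $I$ without special times.

\medskip\noindent{\bf Step 3. The slow partner cannot make a full turn.}
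We may assume that $z_{j'}$ lies on the segment at some time in $I$. By (c), $|z_{j'}-z_j|<|a|$ throughout. At that time $z_j\cdot a^\perp=z_{j'}\cdot a^\perp$. Since $I$ has no special times, no fast particle has its projection on $a^\perp$ between those of $z_j$ and $z_{j'}$ during $I$. Thus the closed triangle with vertices $z_j$, $z_{j'}$, $c$ contains no other particle.

Suppose that $z_{j'}-z_j$ makes a full turn between two consecutive times $t'<t''$ in $I$ at which $z_{j'}$ lies on the segment. For $t\in(t',t'')$, extend $\tau$ along the following path. It goes from $c$ towards $z_j$, follows an infinitesimal arc around $z_j$ through the angle turned since $t'$, and then goes straight to $z_{j'}$. These paths depend continuously on $t$ and cross no particle. So $\hat J_j=\tau J_j\tau^{-1}$ and $\hat J_{j'}=\tau J_{j'}\tau^{-1}$ are constant matrices.

By \eqref{transport}, $\tau U^{-1}=1+O(\rho)$ on these paths. Let $e_0$ be the coframe at $x_j(t_0)$. Integrating \eqref{Dq} from $z_j$ to $z_{j'}$, and using \eqref{est1} and \eqref{adapted}, we find
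\[
\hat J_j\,\tau q(x_{j'})=\hat J_j\Big(e_0(0,z_{j'}-z_j)+O\big(\e|z_{j'}-z_j|\big)\Big).
\]
Since $\hat J_j=J(\bar p_j(t_0))+O(\e)$, the right side is a nonvanishing curve in the plane $\mathrm{ran}\,\hat J_j$, and it turns by $2\pi+O(\e)$. On the other hand, $\tau q(x_{j'})=o+O(\rho)$ lies in the fixed plane $\ker\hat J_{j'}$. It is therefore a positive multiple of a point on a fixed affine line. So the left side turns by at most $\pi$, a contradiction.

It follows that the net turning is zero between the first and the last time in $I$ at which $z_{j'}$ lies on the segment. A convex neighbourhood of the moving triangle contains only the two particles. Between these two times they form the trivial braid in it. Hence $W$ takes the same value at both times, if $z_{j'}$ is passed on the same side. The total change of $W$ on $I$ thus comes from at most one change of side, and it is $O(m)$. This proves \eqref{claim}.

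\medskip\noindent{\bf Step 4. Conclusion.}
Consider the path that goes from $z_j(t_0)$ to $c(t_0)$, follows $c$, and returns to $z_j(t_1)$. Let $\Pi$ be its transport for $\nabla$. By \eqref{claim} and \eqref{transport},
\[
\JJ_j(t_1)=\Pi\,\JJ_j(t_0)\,\Pi^{-1}+O(\rho^2\log N).
\]
This path and the arc of the $j$-th geodesic have length $O(\rho)$ and lie in a ball of radius $O(\rho)$. By Lemma \ref{lem:vel}, their total displacements differ by $O(\rho\e)$. Freezing the coefficients of $\nabla$ gives $\Pi=\bar\Pi+O(\rho\e)$, which proves the lemma.
\end{proof}

\begin{proposition}\label{prop:stab}
There is $\kappa$ such that the following holds for large $N$. Consider a Lipschitz motion through close states, starting at $t=0$ with $z_k=\bar z_k$ and $\beta_k\le C\rho_0$. Then $|z_k-\bar z_k|\le\rho/2$ and $\beta_k\le\e/2$ for all $k$, as long as the motion lasts.
\end{proposition}

\begin{proof}
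By Lemma \ref{lem:vel},
\[
|z_k-\bar z_k|(t)\le C\int_0^t\e(t')\,dt'\le\frac C\kappa\,\rho(t).
\]
Cut $[0,t]$ into steps $[t_i,t_i+\rho(t_i)]$, the last one possibly shorter, and apply Lemma \ref{lem:step} to each. The generator $J(\bar p_k)$ is parallel along the $k$-th geodesic, and the transports along this geodesic are uniformly bounded. So the errors add up to
\[
\beta_k(t)\le C\rho_0+C\log N\Big(\int_0^t\rho(t')\,dt'+\rho(t)^2\Big)\le\Big(\frac C\kappa+o(1)\Big)\e(t).
\]
It suffices to take $\kappa=4C$.
\end{proof}

\section{Existence of the particle spacetime}

\subsection{The initial state}

Almost surely the sampled points have distinct abscissas and distinct ordinates, and no three are collinear. Suppose that the generators to the left of $z_k$ have been constructed, and that $\alpha(x_k)$ is small. Then the plane $U_0U^{-1}\mathrm{span}(o,\bar p_k)$ is within $C\alpha(x_k)$ of $\ker J(\bar p_k)$. So \eqref{init} defines $J_k$, and $\beta_k\le C\alpha(x_k)$. Inserting this in \eqref{alpha} and arguing from left to right, we obtain
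\[
\alpha(x_k)+\beta_k\le C\rho_0\qquad\mbox{for all }k.
\]
The initial state is therefore well defined and close, and it satisfies the assumptions of Proposition \ref{prop:stab}.

Describe it by the generators $P_0(x_k)J_kP_0(x_k)^{-1}\in\OO$, listed in increasing order of $y_k$.

\begin{lemma}\label{lem:ac}
On the event of Lemma \ref{lem:sample}, the law of this element of $\OO^N$ is absolutely continuous.
\end{lemma}

\begin{proof}
Near almost every sample in the event, the map from the sample to $\OO^N$ is smooth. It is triangular when the particles are ordered by $s_k$. Its $k$-th diagonal block is the differential of
\[
(z,p)\mapsto\mathrm{span}\big(P_0q,\ P_0U^{-1}p\big),
\]
evaluated at $x=x_k$ with the other particles fixed. If $(\delta z,\delta p)$ is in its kernel, the variations of both spanning vectors lie in the plane. For the first vector, \eqref{Dq} and \eqref{est1} give
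\[
e(0,\delta z)+O(\e|\delta z|)\in\mathrm{span}(o,p),
\]
so $\delta z=0$. For the second, $\delta p\in\mathrm{span}(o,p)\cap T_p\HH=\{0\}$. The map is thus a local diffeomorphism almost everywhere on the event.
\end{proof}

\subsection{Absence of collisions}

Identify $\omega\in\mathfrak{so}(2,1)$ with a vector $\omega^*\in\R^{2,1}$ by the Lorentzian cross product. The quadratic form $\mathrm{Pf}\,\xi(\omega,b)=\langle\omega^*,b\rangle$ on $\mathfrak g$ is invariant under $G$, see \cite{Wit}. For $h\in G$ we have $h-h^{-1}\in\mathfrak g$, and we set
\[
\sigma(h)=\mathrm{Pf}(h-h^{-1}).
\]
This function is analytic and invariant under conjugation. It satisfies $|\sigma(h)|\le C|ho-o|$ on bounded subsets of $G$.

\begin{lemma}\label{lem:gen}
For almost every element of $\OO^N$, the holonomy $h$ of every simple loop that encloses $n$ particles, with $2\le n\le1/m$, satisfies $\sigma(h)\ne0$.
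\end{lemma}

\begin{proof}
There are countably many classes of loops. Each is the image under a braid of the loop around the first $n$ particles. Braids act on $\OO^N$ by diffeomorphisms, generated by the moves $(J,J')\mapsto(e^{mJ}J'e^{-mJ},J)$. So it suffices to show that the analytic function $\sigma(e^{mJ_1}\cdots e^{mJ_n})$ is not identically zero.

Take $h_1=e^{(n-1)mJ(p_1)}$ and $h_2=e^{mJ(p_2)}$, where $p_1\ne p_2$ are close to each other, and let $R=h_1h_2$. The vector $v=(R-R^{-1})^*$ is fixed by $R$. It is nonzero because $0<nm\le1$. Conjugate $h_2$ by $\exp(\eta\,\xi(0,b))$. The derivative of $\sigma$ at $\eta=0$ is
\[
2\big\langle h_1(1-h_2)b,\,v\big\rangle .
\]
Suppose that it vanishes for all $b$. Then $h_1^{-1}v=h_2v$ is parallel to $p_2$. Hence $v$ is parallel to $p_2$ and is fixed by $h_1$. This contradicts $p_1\neq p_2$.
\end{proof}

By Lemma \ref{lem:ac} we may assume that the initial state has this property.

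\begin{lemma}\label{lem:coll}
Consider a Lipschitz motion through close states on $[0,t^*)$, starting from the initial state. Then the limits $z_k(t^*)$ are distinct.
\end{lemma}

\begin{proof}
The limits exist by Lemma \ref{lem:vel}. Suppose that exactly $n\ge2$ particles converge to the same point. By \eqref{sums}, $nm\le1$. For small $r$, and $t$ close enough to $t^*$, the square of side $r$ centred at this point encloses exactly these particles. Let $h$ be its holonomy, read in the frame $U_0$ at one corner.

The boundaries of these squares are freely homotopic, in the complement of the worldlines, to one simple loop at time $0$. So $\sigma(h)$ is a nonzero constant. By \eqref{transport}, $h$ is bounded. Integrating $Dq$ around the square shows that $h$ moves the vector $U_0q=o+O(\e)$ by $O(r)$. After conjugation by a bounded element of $G$, this gives $|\sigma(h)|\le Cr$. Letting $r\to0$, we reach a contradiction.
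\end{proof}

\subsection{Continuation of the motion}

We use Clarke's implicit function theorem \cite[Section 7.1]{Cla} in the following form. Let $\Psi(t,Z)$ be a continuous selection among finitely many smooth maps, all vanishing at $(t_0,Z_0)$. Suppose that every convex combination of their Jacobians in $Z$ at this point is invertible. Then the zero set of $\Psi$ near $(t_0,Z_0)$ is the graph of a Lipschitz function $Z(t)$.

Take a close state and continue its bundle to nearby configurations $Z=(z_1,\dots,z_N)$. Put
\[
\Psi_k(t,Z)=J_k\,q(x_k)\in\mathrm{ran}\,J_k .
\]
By Lemma \ref{lem:var}, this is a continuous selection of the required kind. For every branch, and $l\neq k$, we have $\partial\Psi_k/\partial z_l=0$ unless $s_l<s_k$. By \eqref{Dq} and \eqref{est1}, the diagonal block, read in the frame $U$, is
\[
\delta z\mapsto\JJ_k\big(e(0,\delta z)+O(\e|\delta z|)\big).
\]
Any convex combination of such maps is an isomorphism from $\R^2$ onto $\mathrm{ran}\,\JJ_k$. So every close state extends, for a short time, to a unique Lipschitz motion through adapted states.

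Start from the initial state, and let $[0,t^*)$ be the maximal interval on which this motion exists and stays close. Suppose that $t^*<T$. By Lemma \ref{lem:coll} there is a limit state at $t^*$. The maps $U(x_k)$ are continuous, and their determinants are $1+O(\e)$ by Lemma \ref{lem:alpha}. So the limit state is adapted. By Proposition \ref{prop:stab} it satisfies \eqref{close} with strict inequalities. The motion then continues through close states beyond $t^*$, a contradiction.

The motion therefore exists on $[0,T)$, and likewise on $(-T,0]$. From here on $\e$ stands for $\e(T)$.

\subsection{The metric and proof of Theorem \ref{main}}

The motion gives a flat bundle $E$ over the complement of the worldlines in $\Omega$, and a locally Lipschitz section $q$. By \eqref{Dq} and Lemmas \ref{lem:alpha}, \ref{lem:dU} and \ref{lem:vel},
\[
U_0q=o+O(\e),\qquad U_0Dq=e+O(\e)\quad\mbox{a.e.}
\]
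The values of $e$ are orthogonal to $o$ for $Q$. Hence the same estimates hold for $\hat q=q/\sqrt{Q(q)}$.

$\bullet$ Away from the worldlines. Near a point $x_0$, choose a parallel $G$-trivialization $\tau$ with $\tau U^{-1}=1+O(\e)$. The map $\mathcal D=\tau\hat q$ takes values in $\X$, and its differential is $e(x_0)+O(\e)$ almost everywhere. So it is a bi-Lipschitz chart. Two such charts differ locally by an element of $G$. They define a metric $g_N$ of constant curvature $\Lambda$, with $g_N=g+O(\e)$ almost everywhere.

$\bullet$ Near a point $x_0$ of the $j$-th worldline. Take a small tube around the worldline and slit it along one side. On the slit tube we can again choose $\tau$ with $\tau U^{-1}=1+O(\e)$. Put $\mathcal D=\tau\hat q$ and $\hat J=\tau J_j\tau^{-1}$. By \eqref{adapted}, $\mathcal D$ sends the worldline to the axis of $\hat J$, and
\[
\hat J\mathcal D(x)=\hat J\Big(e(x_0)(0,z-z_j(t))+O\big(\e|z-z_j(t)|\big)\Big).
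\]
So $\mathcal D$ avoids the axis elsewhere. Its polar angle $\phi$ about the axis increases by $2\pi+O(\e)$ in one counterclockwise turn. The two sides of the slit are related by the clockwise rotation $e^{m\hat J}$, so the increase is exactly $2\pi-m$. Thus $\mathcal D$ defines a map from the tube to the model cone, which is a local isometry off the worldline.

Compose it with the homeomorphism that stretches the angle of the cone from $2\pi-m$ to $2\pi$. The result is
\[
\exp\Big(-\frac{m\phi}{2\pi-m}\hat J\Big)\mathcal D .
\]
This map is continuous across the slit. Its differential is $e(x_0)+O(\e)$, because $|d\phi|\,|\hat J\mathcal D|\le C$ and $m\le\e$. It is therefore a bi-Lipschitz homeomorphism near $x_0$. Hence a neighbourhood of $x_0$ is isometric to a piece of the model cone.

We have made $\Omega$ into a cone spacetime with developing section $\hat q$, and it has the required Cauchy data at $t=0$. Together with \eqref{close} and Lemma \ref{lem:vel}, the above gives
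\[
\|g_N-g\|_{L^\infty(\Omega)}+\max_k\|z_k-\bar z_k\|_{W^{1,\infty}}\le C\e\le N^{-1/2}e^{C'\sqrt{\log N}} .
\]
We have discarded only a null set and the event excluded in Lemma \ref{lem:sample}. This completes the proof of Theorem \ref{main}. \qed

\section{Examples}

\subsection{Globally hyperbolic developments}
Consider smooth initial data for \eqref{EV} on $\R^2$, with $f\not\equiv0$ compactly supported, and any smooth globally hyperbolic development of them. By \cite{BeS}, it splits smoothly as $\R\times\R^2$, with spacelike Cauchy slices and with the initial surface at $t=0$. Every compact subset then lies in a region $\Omega$ for which {\bf (H1)}--{\bf (H2)} hold. So the mean-field limit holds on every compact subset of the development.

\subsection{Large data without symmetry}
Let $\Lambda=0$, and let $n\in C_c^\infty(\R^2)$ be nonnegative with $0<\int n<2\pi$. Solve $-(\partial_s^2+\partial_y^2)\psi=n$ by the logarithmic potential. Take the complete metric $e^{2\psi}|dz|^2$, zero second fundamental form, and $f=ne^{-2\psi}h(p)$. Here $h\in C_c^\infty(\HH)$ is nonnegative, even in the spatial components of $p$, and normalized by $\int(p^0)^2h\,dp=1$. These data satisfy the constraints, so they have a smooth development \cite{CB}, to which Theorem \ref{main} applies.

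\subsection{Parallel cosmic strings}
For $\Lambda=0$, the product of a cone spacetime with a line is a $(3+1)$-dimensional spacetime with $N$ moving parallel cosmic strings. Theorem \ref{main} shows that these spacetimes converge uniformly to the product of $(\Omega,g)$ with a line.

\begin{remark}
The proof uses a vacuum half-space in which the rays end. It does not cover closed Cauchy surfaces, and it makes no claim about small bodies in $3+1$ dimensions.
\end{remark}

\end{document}
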